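\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,xy}
\xyoption{all}

\newcommand{\Da}{{\mathcal D}}
\newcommand{\Na}{{\mathcal N}}
\newcommand{\Pa}{{\mathcal P}}
\newcommand{\Ha}{{\mathcal H}}
\newcommand{\Oa}{{\mathcal O}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sF}{{\mathsf F}}
\newcommand{\sR}{{\mathsf R}}
\newcommand{\sL}{{\mathsf L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{{\mathbf R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
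\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large Derived Category Monodromy from Massless Branes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the monodromy of a finite distance degeneration of Bridgeland stability conditions is determined, up to finite order, by the objects that become massless. On a Calabi--Yau threefold with mutually orthogonal vanishing charges, it is a product of $EZ$--twists over finite dimensional algebras. This proves, in the setting of stability conditions, the conjecture of Kontsevich, Horja and Morrison on conifold monodromy. {\it MSC (2020): 14F08; 14J32; 14J33.}
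\end{abstract}

\section{Introduction}

Let $X$ be a smooth complex projective Calabi--Yau variety, $\Da$ its bounded derived category of coherent sheaves, and $\Lambda$ its numerical Grothendieck group. Let $\sigma_\tau=(Z_\tau,\Pa_\tau)$ be a holomorphic family of stability conditions on $\Da,$ parametrized by the upper half plane, such that $\sigma_{\tau+1}=\Phi\sigma_\tau$ for an autoequivalence $\Phi.$ With $q=e^{2\pi i\tau},$ there is a diagram
\begin{equation}\label{diag}
\begin{split}
\xymatrix{
\HH \ar[r]^-{\sigma} \ar[d]_q & \Stab(\Da) \ar[d]\\
\Delta^* \ar[r] & \Stab(\Da)/\langle\Phi\rangle .}
\end{split}
\end{equation}
Suppose that $\Phi$ is quasi--unipotent on $\Lambda$ and that $Z_\tau$ has a limit $Z_\infty$ as $q\to0.$ In the picture of Douglas \cite{Do} and Bridgeland \cite{Br3}, $\Delta^*$ is a small punctured disc around a finite distance component of the discriminant in the stringy K\"ahler moduli space, and $Z_\tau$ is given by the periods of the mirror.

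We study $\Phi$ using only these assumptions, and obtain two results.

The first (theorem \ref{thm1}) holds for any triangulated category. Near the puncture, every stable object whose limiting central charge is zero becomes massless. These objects generate a thick subcategory $\Na,$ to which $\sigma_\tau$ restricts. If a twist along $\Na$ acts on the stability conditions of $\Na$ as $\Phi$ does, then it agrees with $\Phi$ up to finite order. In particular, monodromy of infinite order forces a massless object to exist.

The second (theorem \ref{thm2}) constructs the twist in dimension three, when the classes with vanishing limiting period are mutually orthogonal. The massless objects then form the module category of a finite dimensional self--injective algebra $A.$ Its projective generator $P$ satisfies
$$
\Ext^*(P,P)=A\oplus A^\vee[-3],
$$
which is the $EZ$--spherical condition of Horja \cite{H} with $A$ in the role of the base. The monodromy is a product of the resulting twists. If $\Phi$ acts on $\Lambda$ by the Picard--Lefschetz formula, and the vanishing cycle is the only primitive class (up to sign) with vanishing limiting period, then exactly one stable object becomes massless. That object is spherical, and $\Phi$ is its Seidel--Thomas twist (corollary \ref{cor}). These statements hold up to autoequivalences acting trivially on the relevant component of $\Stab(\Da),$ an ambiguity already present in (\ref{diag}).

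Strominger \cite{St} explained the conifold singularity by a massless brane. The statement that the monodromy is the spherical twist \cite{ST} of this brane is conjecture 1 of \cite{AHK}, where it is attributed to Kontsevich, Horja and Morrison. Horja \cite{H} proposed that the other components of the discriminant give $EZ$--twists. Aspinwall and Douglas \cite{AD}, and Aspinwall, Horja and Karp \cite{AHK}, gave physical arguments that derive the monodromy from the massless branes. Theorem \ref{thm1} makes this principle rigorous, and theorem \ref{thm2} derives the existence and the sphericity of the branes, which are inputs in those arguments.

The rigorous results known to us are of two kinds. Some compute the stability manifold of a particular category, such as a K3 surface \cite{Br2} or the local projective plane \cite{BM}, and read off the monodromy. Others describe boundary points of $\Stab(\Da)$ through massless subcategories \cite{Bo}, \cite{BPPW}, \cite{HLJR}. These assume a convergence or support property in the limit, which has been verified in examples \cite{BMS}, \cite{RV}. We assume nothing about the stable objects near the puncture. The control comes from a maximum principle for stable objects (lemma \ref{max}), applied to the Picard--Fuchs equation. Twists over finite dimensional algebras were introduced by Toda \cite{To}, Donovan and Wemyss \cite{DW}, and Kawamata \cite{Ka}.

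This falls short of the whole proposal of \cite{H} in three respects. We do not construct the family (\ref{diag}). We do not identify the massless objects, for instance with $\Oa_X$ on the primary component. Finally, when the massless charges are not mutually orthogonal, or the dimension is not three, we can recognize the twist but we do not prove that it exists.

\subsection{Notation and standard facts}

We fix a $\CC$--linear triangulated category $\Da$ and a surjection $v:K(\Da)\to\Lambda$ onto a lattice of finite rank. Autoequivalences are assumed to descend to $\Lambda.$ Stability conditions $(Z,\Pa)$ have the support property with respect to $\Lambda,$ and $\Phi(Z,\Pa)=(Z\circ\Phi^{-1},\Phi\Pa).$

The {\it factors} of an object are the stable Jordan--H\"older factors of its Harder--Narasimhan (HN) factors. We write $\phi^\pm(E)$ for the extreme phases, $m(E)$ for the mass, and $d$ for the distance between slicings. The following facts are standard.
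\begin{itemize}
\item $\phi^\pm$ and $m$ are continuous. Two stability conditions with the same central charge and $d<1$ coincide (\cite{Br1}, lemma 6.4).
\item Objects of bounded mass have finitely many classes. Stability of a given object is an open condition (\cite{Br2}, section 9; \cite{BM}, proposition 3.3).
\item Mass is subadditive on distinguished triangles \cite{Ik}.
\end{itemize}
By the first fact, an autoequivalence that is trivial on $\Lambda$ and fixes a stability condition fixes its whole connected component.

We also use a consequence of Dini's monotonicity criterion.
\begin{itemize}
\item[$(*)$] Suppose a continuous function on an interval is touched from below at every point, or from above at every point, by a differentiable function with derivative in $[\alpha,\beta].$ Then all its difference quotients lie in $[\alpha,\beta].$
\end{itemize}

\section{Main Results}

\subsection{Degenerations and $EZ$--spherical objects over an algebra}

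\begin{definition}
A {\bf degeneration} with monodromy $\Phi$ is a holomorphic family $\sigma_\tau\in\Stab(\Da),$ defined for $\Im\tau\gg0,$ such that $\sigma_{\tau+1}=\Phi\sigma_\tau,$ the action of $\Phi$ on $\Lambda$ is quasi--unipotent, and $Z_\tau$ tends to a limit $Z_\infty$ as $\Im\tau\to\infty,$ uniformly for $0\le\Re\tau\le1.$

An object $E$ is {\bf massless} if $m_{iy}(E)=O(e^{-cy})$ for some $c>0.$
\end{definition}

By subadditivity, the massless objects form a thick subcategory $\Na.$ We put $\Lambda_\Na=v(K(\Na)),$ and write $\Stab^\circ$ for the component containing the family.

A {\it Calabi--Yau category of dimension three} will mean an idempotent complete, Ext--finite triangulated category with a dg enhancement and Serre functor $[3],$ whose Euler form $\chi$ descends to $\Lambda.$

\begin{definition}\label{def:EZ}
An object $P$ of such a category is {\bf $EZ$--spherical over} $A=\End(P)$ if $A$ is self--injective, $\Ext^i(P,P)=0$ for $i\ne0,3,$ and $\RHom(P,E)$ is a perfect complex of $A$--modules for every $E.$
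\end{definition}

Here $A$ acts through $A\simeq\tau_{\le0}\RHom(P,P)\to\RHom(P,P).$

\begin{proposition}\label{twist}
If $P$ is $EZ$--spherical over $A,$ then
$$
T_P(E)=\Cone\big(\RHom(P,E)\otimes_A^{\mathbf L}P\to E\big)
$$
is an autoequivalence.
\end{proposition}

\begin{proof}
The functor $\sF=-\otimes^{\mathbf L}_AP$ on perfect complexes has right adjoint $\sR=\RHom(P,-).$ The complex $\RHom(E,P)\cong(\sR E)^\vee[-3]$ is perfect, because $A$ is self--injective. Its $A$--linear dual gives a left adjoint $\sL E.$

By Serre duality, the cone $\mathsf C$ of ${\rm Id}\to\sR\sF$ is the tensor product with $A^\vee[-3],$ which is an equivalence. The canonical map $\sR E\to\sR\sF\sL E\to\mathsf C\sL E=\RHom(E,P)^\vee[-3]$ sends $f$ to $g\mapsto{\rm tr}(gf),$ so it is an isomorphism. By theorem 1.1 of \cite{AL}, these two conditions imply that the twist is an equivalence.
\end{proof}

\subsection{A maximum principle and the periods of stable objects}

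Fix a degeneration. The periods $\tau\mapsto Z_\tau(E)$ span a space of some dimension $r,$ invariant under $\tau\mapsto\tau+1.$ By Fuchs' theorem, it is the solution space of an equation
$$
f^{(r)}=\sum_{j<r}c_j(q)f^{(j)},\qquad f'=df/d\tau,
$$
with the $c_j$ holomorphic at $q=0.$ Let $\Omega(q)$ be its companion matrix. The eigenvalues of $\Omega(0)$ have the form $2\pi ia,$ with eigenvectors $e_a=(1,2\pi ia,\dots,(2\pi ia)^{r-1}).$ The {\it exponents} $a$ are rational, by quasi--unipotence. Since the solutions are bounded, all $a\ge0$ and the exponent $0$ is at most simple. Let $\gamma$ be the least positive exponent, or $1$ if there is none.

For $f(\tau)=Z_\tau(E)\neq0$ put
$$
x_\tau(E)=\frac{(f,f',\dots,f^{(r-1)})}{f}=(x_0,\dots,x_{r-1}),\qquad
\omega_\tau(E)=\frac{f'}{2\pi if},\qquad
z_\tau(E)=\frac{Z_\infty(E)}{f}.
$$
Then
\begin{equation}\label{riccati}
x'=\Omega x-2\pi i\omega x,\qquad z'=-2\pi i\omega z.
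\end{equation}
Both $\omega$ and $z$ are linear functions of $x$ with coefficients holomorphic at $q=0.$ At $q=0$ we have
\begin{equation}\label{values}
\omega(e_a)=a,\qquad z(e_0)=1,\qquad z(e_a)=0\quad(a>0).
\end{equation}
For $\omega$ this is clear. If $0$ is not an exponent, then $z=0.$ Otherwise the adjoint equation $\lambda'=-\lambda\Omega$ has a solution holomorphic in $q$ with $\lambda(0)e_0=1,$ because $2\pi in+\Omega(0)$ is invertible for $n\ge1.$ The function $\lambda\cdot(f,\dots,f^{(r-1)})$ is constant, so it equals $\lim f.$ Thus $z=\lambda x.$

If $E$ is semistable, then $x_\tau(E)$ is a convex combination of the values on its factors. This gives a maximum principle, even though walls may be dense.

\begin{lemma}\label{max}
Let $D$ be a closed subset of $\CC$ on which the family is defined. Let $\psi(\tau,x)$ be continuous, and convex in $x.$ Put $\psi_F(\tau)=\psi(\tau,x_\tau(F))$ and
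$$
u(\tau)=\sup\{\psi_F(\tau): F\ \text{is $\sigma_\tau$--stable}\}.
$$
Then $u$ is upper semicontinuous. Suppose it attains its maximum on $D$ at $\tau_*.$ For every $\eta>0$ there are $\tau_1\in D$ with $|\tau_1-\tau_*|<\eta,$ and a $\sigma_{\tau_1}$--stable $F,$ such that $\psi_F(\tau_1)>u(\tau_*)-\eta$ and $\psi_F(\tau)-\eta|\tau-\tau_*|^2$ has a local maximum on $D$ at $\tau_1.$
\end{lemma}

\begin{proof}
By the support property, $x_\tau$ is locally bounded on stable objects. If $F$ is stable at a point $\tau'$ near $\tau,$ its $\sigma_\tau$--factors have nearly equal phases. Hence $x_{\tau'}(F)$ is close to a convex combination of their values, uniformly in $F.$ This gives semicontinuity.

Choose $\rho<\min(\eta,1)$ such that $d(\Pa_\tau,\Pa_{\tau_*})<1/8$ on $D'=D\cap\{|\tau-\tau_*|\le\rho\}.$ Choose $F_0$ stable at $\tau_*$ with $\psi_{F_0}(\tau_*)>u(\tau_*)-\eta\rho^2.$ Consider the set
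$$
\Sigma=\{(\tau,v(E)):\ \tau\in D',\ E\ \text{is $\sigma_\tau$--semistable},\ |Z_{\tau_*}(E)|\le|Z_{\tau_*}(F_0)|\}.
$$
The objects that occur have bounded mass at each point of $D'.$ So they have finitely many classes, and so do their HN factors at any given $\tau\in D'.$ Distinct phases of these HN factors are therefore uniformly separated. It follows that such an object, if semistable at a point close enough to $\tau,$ is semistable at $\tau.$ Thus $\Sigma$ is compact.

Let $\psi_E(\tau)-\eta|\tau-\tau_*|^2$ attain its maximum on $\Sigma$ at $(\tau_1,v(E)).$ By the choice of $F_0,$ we have $|\tau_1-\tau_*|<\rho.$ By convexity, some factor $F$ of $E$ has $\psi_F(\tau_1)\ge\psi_E(\tau_1).$ The values of $Z_{\tau_*}$ on the factors of $E$ lie in a sector of angle $\pi/4,$ so $|Z_{\tau_*}(F)|\le|Z_{\tau_*}(E)|.$ Since $F$ remains stable near $\tau_1,$ we have $(\tau,v(F))\in\Sigma$ for all nearby $\tau\in D.$ The lemma follows.
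\end{proof}

\begin{proposition}\label{hull}
As $\Im\tau\to\infty,$ the distance from $x_\tau(F)$ to the convex hull of the $e_a$ tends to zero, uniformly in the $\sigma_\tau$--stable object $F.$
\end{proposition}

\begin{proof}
We may assume $r\ge2.$ We first show, by a rescaling argument in the manner of Zalcman \cite{Za}, that
$$
R(\tau)=\sup_F\max_{1\le j<r}|x_j(F)|^{1/j}
$$
is bounded for $\Im\tau\gg0.$

Suppose not, and fix $L>0.$ Then there are points $\tau_0$ with $R=R(\tau_0)$ arbitrarily large and $R(\tau)\le2R$ for $|\tau-\tau_0|\le L/R.$ To find one, start where $R$ is large and move to a point violating the inequality, as long as there is one. The steps decrease geometrically and $R$ is locally bounded, so the process stops.

Put $s=R(\tau-\tau_0)$ and $\xi_j=R^{-j}f^{(j)}/f.$ For stable objects and $|s|\le L,$ we have $|\xi_j|\le2^j$ for $j<r,$ and
$$
d\xi_j/ds=\xi_{j+1}-\xi_1\xi_j,\qquad \xi_r=O(1/R).
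$$
With $\xi_r=0,$ this vector field on the space of $\xi=(\xi_1,\dots,\xi_{r-1})$ vanishes only at the origin. So there is $c>0,$ independent of $L,$ such that $|d\xi/ds|^2\ge c$ when $|\xi|^2\ge1/2$ and $R$ is large.

Apply lemma \ref{max} to $\psi=|\xi|^2-c|s|^2/2$ on the disc $|s|\le L.$ We have $u\ge1$ at the center, and $u<0$ on the boundary if $L$ is large. So the maximum is interior, and the object provided by the lemma has $|\xi|^2\ge1/2.$ The Laplacian of $\psi_F$ in $s$ is then $4|d\xi/ds|^2-2c\ge2c.$ This is impossible at the local maximum when $\eta$ is small. Hence $|x_\tau(F)|\le C_0$ for some constant $C_0.$

Now let $B$ be a closed ball, with center $b,$ containing the $e_a$ in its interior. At $q=0,$ the vector field (\ref{riccati}) on $\{x_0=1\}$ vanishes only at the $e_a.$ So $|x'|^2\ge c'>0$ for $x\notin B,$ $|x|\le C_0$ and $\Im\tau\gg0.$

Suppose a stable object has $x_{\tau_0}\notin B,$ with $\Im\tau_0$ large. Apply the lemma to $\psi=|x-b|^2-c'|\tau-\tau_0|^2/2,$ on the disc about $\tau_0$ of a fixed radius $L$ with $c'L^2>2(C_0+|b|)^2.$ The maximum is again interior, the resulting object has $x\notin B,$ and the Laplacian is at least $2c'.$ This is a contradiction. To conclude, note that any neighborhood of the convex hull contains a finite intersection of such balls.
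\end{proof}

Call a stable object $F$ {\it light} if $Z_\infty(F)=0,$ and {\it heavy} otherwise. The next result applies to all heavy objects, however small $Z_\infty(F)$ may be.

\begin{proposition}\label{cone}
Let $0<\eps<1/2.$ For $\Im\tau\gg0,$ every heavy $\sigma_\tau$--stable object $F$ satisfies $|\arg z_\tau(F)|\le\pi\eps.$
\end{proposition}

\begin{proof}
Let $W=\{|\arg z|\le\pi\eps\}\cup\{0\}$ and $g(z)=\dist(z,W).$ The function $g$ is convex, Lipschitz and positively homogeneous. By proposition \ref{hull} and (\ref{values}), there is a half plane $D=\{\Im\tau\ge y_0\}$ on which $z$ is bounded, and on which every stable object with $z\notin W$ has $z$ close to $0$ and $\Re\omega\ge\gamma/2.$

Suppose that $g(z)=g_0>0$ for some object stable at $\tau_0\in D.$ Take $\psi=g(z)-\gamma g_0|\tau-\tau_0|.$ Then $u$ attains a maximum on $D,$ which is at least $g_0.$ Lemma \ref{max} gives $F$ and $\tau_1$ with $g(z)\ge g_0/2.$

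Move along $\tau_1+it/\omega,$ where $\omega=\omega_{\tau_1}(F)$ and $t\ge0.$ This ray stays in $D,$ since $\Re\omega>0.$ By (\ref{riccati}), $dz/dt=2\pi z$ at $t=0,$ so $g(z)$ increases at the rate $2\pi g(z)\ge\pi g_0.$ The two subtracted terms increase at a rate at most $2g_0+O(\eta).$ For small $\eta,$ this contradicts the local maximum.
\end{proof}

We can now state the main results.

\begin{thm}\label{thm1}
Let $\sigma_\tau$ be a degeneration on a triangulated category, with monodromy $\Phi$ and massless subcategory $\Na.$
\begin{itemize}
\item[i)] There is $y_0$ such that, for $\Im\tau\ge y_0,$ an object lies in $\Na$ if and only if all its $\sigma_\tau$--factors are light. In particular $\Phi\Na=\Na,$ and $\sigma_\tau$ restricts to a stability condition on $\Na.$
\item[ii)] Let $T$ be an autoequivalence such that every object $E$ admits a morphism $E\to T(E)$ with cone in $\Na,$ and $T(\sigma_\tau|_\Na)=\sigma_{\tau+1}|_\Na$ for $\Im\tau\gg0.$ Then $\Psi=T^{-1}\Phi$ has finite order $k$ on $\Lambda,$ and $\Psi^k$ acts trivially on $\Stab^\circ.$
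\end{itemize}
In particular, if $\Na=0,$ then $\Phi$ acts on $\Stab^\circ$ with finite order.
\end{thm}

For $j\ge1,$ let $\Na_j$ consist of the objects whose mass along the imaginary axis is $O(|q|^{j-1+c})$ for some $c>0.$ Thus $\Na_1=\Na.$

\begin{thm}\label{thm2}
Let $\sigma_\tau$ be a degeneration on a Calabi--Yau category of dimension three. Assume that $\Phi$ is unipotent on $\Lambda$ and trivial on $\Lambda_\Na,$ that $\chi$ vanishes on $\Lambda_\Na,$ and that no nonzero element of $\Lambda_\Na$ is orthogonal to $\Lambda.$ Then $\Na_j=0$ for $j\gg0,$ and the following hold for fixed $\tau$ with $\Im\tau\gg0.$
\begin{itemize}
\item[i)] The heart $\Na_j\cap\Pa_\tau(0,1]$ is the category of finite dimensional modules over a finite dimensional algebra $A_j.$ Its basic projective generator is $EZ$--spherical over $A_j.$ Let $T_j$ be the twist.
\item[ii)] $\Phi\cong T_1T_2T_3\cdots\Psi,$ where $\Psi$ acts trivially on $\Lambda$ and on $\Stab^\circ.$
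\end{itemize}
\end{thm}

\begin{remark}
The hypotheses can be checked on the periods alone. They all hold if $\chi$ is nondegenerate and vanishes on $K=\{\kappa\in\Lambda:Z_\infty(\kappa)=0\}.$ Indeed $\Lambda_\Na\subset K,$ and $(\Phi-1)\Lambda\subset K$ because $Z_\infty\circ\Phi=Z_\infty.$ For $\kappa\in K$ and $w\in\Lambda,$ we get $\chi(\Phi\kappa-\kappa,\Phi w)=\chi(\kappa,w-\Phi w)=0.$ So $\Phi$ is trivial on $K,$ and $(\Phi-1)^2=0.$
\end{remark}

\begin{corollary}\label{cor}
Let $\sigma_\tau$ be a degeneration on a Calabi--Yau category of dimension three. Let $\delta\in\Lambda$ be primitive, with $\chi(\delta,-)\ne0.$ Suppose that $\Phi$ acts by
$$
w\mapsto w-k\,\chi(\delta,w)\,\delta,\qquad k\ne0,
$$
and that $\Lambda_\Na\subset\ZZ\delta,$ as is the case when $K=\ZZ\delta.$

Then the massless stable objects form, up to shift, a nonempty finite set $\{S_i\},$ of classes $n_i\delta$ with $n_i>0.$ If $Z_\tau(\delta)$ vanishes to order $a$ in $q,$ then $\Phi\cong T_P^a\Psi$ with $\Psi$ trivial on $\Stab^\circ,$ where $P=\bigoplus P_i$ is the sum of the projective covers of the $S_i.$ Moreover,
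\begin{equation}\label{count}
k=a\sum_{i,j}n_in_j\dim\Hom(P_i,P_j).
\end{equation}
In particular $k>0.$ If $k=1,$ there is exactly one massless stable object $S$ up to shift, it is spherical, and $\Phi\cong T_S\Psi.$
\end{corollary}

\subsection{Proof of the first theorem}

Fix a small $\eps>0.$ By propositions \ref{hull} and \ref{cone}, there is a half plane $D=\{\Im\tau\ge y_0\}$ on which every stable object $F$ satisfies
\begin{equation}\label{bounds}
\begin{gathered}
|\omega|\le C,\qquad |z|\le2,\qquad \Re\omega\ge-\eps,\\
\Re\omega\ge\gamma/2\ \text{ if $F$ is light},\qquad |\arg z|\le\pi\eps\ \text{ if $F$ is heavy}.
\end{gathered}
\end{equation}
The constant $C,$ and the constants implicit in $O(\eps)$ below, depend neither on $\eps$ nor on any object. All parameters will lie in $D.$

The phase of a stable object has gradient at most $2C,$ and derivative $2\Re\omega$ in the real direction. The function $\phi^+(E)$ is touched from below by the phase of a stable subobject of the first HN factor, and dually for $\phi^-(E).$ By $(*),$ the functions $\phi^\pm(E)$ are $2C$--Lipschitz, and
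\begin{equation}\label{mono}
\phi^\pm_{\tau+t}(E)\ge\phi^\pm_\tau(E)-2\eps t\qquad(t\ge0).
\end{equation}

To follow the heavy factors, put $G_s(\phi)=(1-is/\pi)\,e^{(s-i\pi)\phi}$ for $s=0,1,$ and
$$
h_s(E,\tau)=\sum_F\Re\big(Z_\infty(F)\,G_s(\phi_\tau(F))\big),
$$
where $F$ runs over the $\sigma_\tau$--factors of $E.$ By (\ref{bounds}),
\begin{equation}\label{hs}
h_s(E,\tau)=(1+O(\eps))\sum_F|Z_\infty(F)|\,e^{s\phi_\tau(F)}.
\end{equation}

\begin{lemma}\label{heavy}
Either $h_s(E,\tau)$ vanishes on all of $D,$ or it is positive on $D$ and its logarithm is Lipschitz with constant $O(\eps).$
\end{lemma}

\begin{proof}
Let $E_i$ be the HN factors at $\tau,$ with phases $\phi_i.$ For $\tau'$ near $\tau,$ the factors of $E$ are the factors $F_{ij}$ of the $E_i.$ Their phases satisfy $|\phi_{ij}-\phi_i|\le2C|\tau'-\tau|.$ By additivity of $Z_\infty,$
$$
h_s(E,\tau')-h_s(E,\tau)=\sum_{i,j}\Re\Big(Z_\infty(F_{ij})\big(G_s(\phi_{ij})-G_s(\phi_i)\big)\Big).
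$$
Now $G_s'(\phi)=-i(\pi+s^2/\pi)e^{(s-i\pi)\phi}.$ So for $\phi$ between $\phi_i$ and $\phi_{ij},$ the real part of $Z_\infty(F_{ij})G_s'(\phi)$ is $O(\eps)$ times its absolute value. By (\ref{hs}), the difference is at most $O(\eps)|\tau'-\tau|\,h_s(E,\tau')$ in absolute value. Hence the zero set is open and closed, and the Lipschitz bound follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm1} i)]
By lemma \ref{heavy}, the property that all factors of $E$ are light does not depend on $\tau\in D.$

Suppose it holds, and let $E_i$ be the HN factors at a point of the imaginary axis. There $\log m_{iy}(E)$ is touched from below by $\log\sum|Z_{iy}(E_i)|,$ whose derivative in $y$ is at most $-\pi\gamma.$ By $(*),$ $E$ is massless.

If it fails, then $2m_{iy}(E)\ge h_0(E,iy)\ge c_Ee^{-O(\eps)y}$ with $c_E>0.$ Since $\eps$ can be made arbitrarily small by raising $y_0,$ the object is not massless.
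\end{proof}

The argument for (\ref{mono}) now also gives
\begin{equation}\label{fast}
\phi^\pm_{\tau+t}(N)\ge\phi^\pm_\tau(N)+\gamma t\qquad(N\in\Na,\ t\ge0).
\end{equation}
The next two lemmas show that heavy factors hardly move while the massless objects pass through them.

\begin{lemma}\label{modN}
Let $E\to E'$ have cone $N\in\Na.$ If $E\in\Pa_\tau(\ge\phi),$ the heavy $\sigma_\tau$--factors of $E'$ have phases at least $\phi.$ If $E\in\Pa_\tau(\le\phi),$ they have phases at most $\phi+2\eps.$
\end{lemma}

\begin{proof}
In the first case, the parts of $E'$ and $N$ with phases less than $\phi$ are isomorphic.

In the second case, suppose that the largest phase $\theta$ of a heavy factor of $E'$ exceeds $\phi+2\eps.$ Take cohomology with respect to the heart $\Pa_\tau[\theta,\theta+1).$ Since $H^0(E)=0,$ there is an exact sequence
$$
0\to H^0(E')\to H^0(N)\to I\to0,\qquad I\subset H^1(E)\in\Pa_\tau[\theta,\phi+1].
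$$
As $H^0(N)\in\Na,$ we get $Z_\infty(H^0(E'))+Z_\infty(I)=0.$ The object $H^0(E')$ has heavy factors, all of phase $\theta,$ and the factors of $I$ have phases in $[\theta,\phi+1].$ So the nonzero values of $Z_\infty$ on all these factors lie in a sector of angle less than $\pi.$ Their sum cannot vanish.
\end{proof}

\begin{lemma}\label{turn}
Let $E\to E'$ have cone in $\Na.$ If $E\in\Pa_\tau(\ge\phi),$ the heavy $\sigma_{\tau+1}$--factors of $E'$ have phases at least $\phi-O(\eps).$ If $E\in\Pa_\tau(\le\phi),$ they have phases at most $\phi+O(\eps).$
\end{lemma}

\begin{proof}
The first claim follows from (\ref{mono}) and lemma \ref{modN}.

For the second, let $\theta$ be the largest phase of a heavy $\sigma_{\tau+1}$--factor of $E'.$ Form the triangle $U\to E'\to V$ with $U\in\Pa_{\tau+1}(\ge\theta)$ and $V\in\Pa_{\tau+1}(<\theta).$ For $U,$ the ratio $h_1/h_0$ equals $e^{\theta+O(\eps)}$ at $\tau+1,$ and therefore also at $\tau,$ by lemma \ref{heavy}. So $U$ has a heavy $\sigma_\tau$--factor of phase at least $\theta-O(\eps).$

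Let $U'$ be the fiber of $E\to V.$ By (\ref{mono}), $V\in\Pa_\tau(\le\theta+2\eps),$ so the $\sigma_\tau$--phases of $U'$ are at most $\max(\phi,\theta-1+2\eps).$ The octahedral axiom gives $U'\to U$ with cone in $\Na.$ Lemma \ref{modN} yields
$$
\theta-O(\eps)\le\max(\phi,\theta-1+2\eps)+2\eps,
$$
which proves the claim for small $\eps.$
\end{proof}

\begin{proof}[Proof of theorem \ref{thm1} ii)]
The functor $\Psi$ preserves $\Na,$ $Z_\infty$ and each $\sigma_\tau|_\Na.$ We proceed in three steps.

{\it Step 1: $d(\Psi\Pa_\tau,\Pa_\tau)=O(\eps).$} Let $E\in\Pa_\tau(\phi).$ Let $F\to T(E)$ be a $\sigma_{\tau+1}$--stable subobject of the first HN factor, of phase $\theta.$ If $F$ is heavy, then $\theta\le\phi+O(\eps)$ by lemma \ref{turn}. If $F$ is light, then $T^{-1}F\in\Pa_\tau(\theta)$ maps nontrivially to $E,$ so $\theta\le\phi.$ The lowest phase is treated dually. Thus $d(T\Pa_\tau,\Pa_{\tau+1})=O(\eps),$ which is the claim.

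{\it Step 2: $d(\Psi^n\Pa_\tau,\Pa_\tau)\le2\eps$ for all $n.$} Write $\Pa=\Pa_\tau$ and $\Pa'=\Psi^n\Pa.$ By step 1 and induction, it is enough to show that $d(\Pa,\Pa')<1/4$ implies $d(\Pa,\Pa')\le2\eps.$ The two slicings agree on $\Na.$ For each of them, a stable object outside $\Na$ has $Z_\infty\ne0,$ with argument within $\pi\eps$ of $\pi$ times its phase.

Let $E\in\Pa(\phi),$ and let $F\to E$ be a $\Pa'$--stable subobject of its first HN factor. Suppose its phase $\theta$ exceeds $\phi+2\eps.$ Then $F\notin\Na,$ since otherwise $F\in\Pa(\theta).$ The cone of $F\to E$ lies in $\Pa'(\le\theta)\subset\Pa(\le\phi+1/2),$ so $F\in\Pa(\phi-1/4,\phi].$ Summing over its $\Pa$--factors, we see that the argument of $Z_\infty(F)$ lies in $\pi[\phi-1/4-\eps,\phi+\eps].$ It also lies in $\pi[\theta-\eps,\theta+\eps],$ a contradiction. The lowest phase is again dual.

{\it Step 3: $\Psi$ has finite order on $\Lambda.$} Fix $\rho>0,$ independent of $\eps,$ with $2C\rho<1/16,$ $\gamma\rho\le1/4$ and $a\rho\le1/4$ for all exponents. Call an object {\it persistent} if it is stable at every point of the segment $J=[\tau,\tau+\rho].$

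The classes of persistent objects generate $\Lambda.$ Indeed, suppose $F$ is stable at one point of $J$ and not at another. The values of $Z_\tau$ on its factors at the second point lie in a sector of angle $\pi/4,$ so each factor has smaller $|Z_\tau|.$ On objects stable somewhere on $J,$ the function $|Z_\tau|$ takes finitely many values below any bound. So we can argue by induction.

It remains to bound the classes of $\Psi^nF$ for persistent $F.$ If $F$ is light, their masses are constant. Let $F$ be heavy, and put $c=\sin(2\pi\gamma\rho).$ If $x_\tau(E)$ is close to a convex combination $\sum t_ae_a,$ the differential equation shows that $Z_{\tau+\rho}(E)/Z_\tau(E)$ is close to $\sum t_ae^{2\pi ia\rho},$ while $z_\tau(E)$ is close to $t_0.$ By proposition \ref{hull}, after raising $y_0,$
\begin{equation}\label{rot}
\Im\frac{Z_{\tau+\rho}(E)}{Z_\tau(E)}+c\,\Re z_\tau(E)\ge c-O(\eps)
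\end{equation}
for all $\sigma_\tau$--stable $E,$ and the ratio is bounded. By summing over factors, the same holds for any $E$ whose $\sigma_\tau$--phases lie in an interval of length $6\eps.$

Along $J,$ the phase of $F$ stays within $\eps$ of a fixed value $\beta$ of $\arg Z_\infty(F)/\pi.$ By step 2, the phases of $E=\Psi^nF$ lie within $3\eps$ of $\beta$ at both ends of $J.$ So the first term of (\ref{rot}) is $O(\eps),$ and
$$
|Z_\tau(E)|\le2|Z_\infty(E)|=2|Z_\infty(F)|.
$$
Thus $m_\tau(\Psi^nF)$ is bounded, and $\Psi$ has some finite order $k$ on $\Lambda.$ By step 2, $\Psi^k$ fixes $\sigma_\tau,$ and hence all of $\Stab^\circ.$
\end{proof}

\subsection{Proof of the second theorem}

Let $\mathcal M\subset\Da$ be a thick subcategory with a stability condition. For an interval $I,$ write $\mathcal M(I)$ for its objects with phases in $I.$ We call $\mathcal M$ {\it approximating} if, for all $E\in\Da$ and $c\in\RR,$ there are morphisms $E\to E'$ and $E''\to E$ with cones in $\mathcal M$ such that
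$$
\Hom(\mathcal M(\ge c),E')=0,\qquad\Hom(E'',\mathcal M(\le c))=0.
$$

\begin{lemma}\label{approx}
The massless subcategory of a degeneration is approximating for $\sigma_\tau|_\Na,$ $\Im\tau\gg0.$
\end{lemma}

\begin{proof}
Let $E=E_0\in\Pa_\tau(\le\phi).$ Using lemma \ref{turn} and truncating repeatedly, we obtain morphisms $E_n\to E_{n+1}$ with cones in $\Na,$ such that $E_n\in\Pa_{\tau+n}(\le\phi+n\,O(\eps)).$ By (\ref{fast}), $\Na(\ge c)\subset\Pa_{\tau+n}(\ge c+n\gamma).$ For small $\eps$ and large $n,$ we can take $E'=E_n.$

The other half follows by applying this to $\Da^{\rm op},$ with central charges $\overline{Z_{-\bar\tau}}$ and slicings $\Pa_{-\bar\tau}(-\phi).$
\end{proof}

\begin{proposition}\label{algebra}
Let $\Da$ be Calabi--Yau of dimension three, and let $\mathcal M$ be approximating, for a stability condition with respect to $\Lambda_{\mathcal M}=v(K(\mathcal M)).$ Assume that $\chi$ vanishes on $\Lambda_{\mathcal M},$ and that no nonzero element of $\Lambda_{\mathcal M}$ is orthogonal to $\Lambda.$

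Then $\Ha=\mathcal M(0,1]$ is the module category of a finite dimensional algebra. Let $S_i$ be its simple objects and $P_i$ their projective covers. Then $P=\bigoplus P_i$ is $EZ$--spherical over $A=\End(P),$ and
\begin{equation}\label{action}
T_P(S_i)\cong S_i[-2],\qquad v(T_PE)=v(E)-\sum_i\chi(S_i,E)\,v(P_i).
\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1: for each $E\in\Da$ there is $Q\in\Ha$ with $\hom(Q,M)\ge\chi(E,M)$ for all $M\in\Ha.$} The construction is modelled on the fundamental domain of \cite{Am}. Changing $E$ by a cone in $\mathcal M$ does not change $\chi(E,M).$ So we may assume $\Hom(\mathcal M(>-1),E)=0.$

Choose a triangle $E''\to E\to N$ with $N\in\mathcal M$ and $\Hom(E'',\mathcal M(\le1))=0.$ Let $N_{>0}\to N\to N_{\le0}$ be its decomposition by phases, and let $\tilde E$ be the fiber of $E\to N_{\le0}.$

The object $\tilde E$ is an extension of $E$ by $N_{\le0}[-1].$ So $\Hom(\mathcal M(>-1),\tilde E)=0,$ and Serre duality gives $\Ext^i(\tilde E,M)=0$ for $i\ge2.$ The triangle $E''\to\tilde E\to N_{>0}$ gives $\Ext^i(\tilde E,M)=0$ for $i<0.$ It also gives $\Hom(\tilde E,M)=\Hom(Q,M),$ where $Q$ is the part of $N$ with phases in $(0,1].$ Hence $\chi(E,M)=\chi(\tilde E,M)\le\hom(Q,M).$

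{\it Step 2: finiteness.} Apply step 1 to $E_l$ and $E_l[1],$ where the $v(E_l)$ form a basis of $\Lambda,$ and add the results. We get $Q\in\Ha$ with
$$
\hom(Q,M)\ge\sum_l|\chi(E_l,M)|=:\|v(M)\|\qquad(M\in\Ha).
$$
By assumption, $\|\cdot\|$ is a norm on $\Lambda_{\mathcal M}\otimes\RR.$ Every stable object of $\Ha$ receives a nonzero map from $Q,$ so it has phase at least $\phi^-(Q)>0.$ Thus the central charges of $\Ha$ lie in a sector of angle less than $\pi.$ Since masses are bounded below, $\Ha$ has finite length, and
$$
{\rm length}(M)\le C_1\|v(M)\|\le C_1\hom(Q,M)
$$
for a constant $C_1.$

Every simple object is a quotient of $Q,$ so there are finitely many. If $M$ has simple socle, then $\hom(Q,M)\le{\rm length}(Q).$ So there is an object $I_i$ of maximal length with socle $S_i.$ A nonsplit extension of a simple object by $I_i$ would have the same socle, so $I_i$ is injective. Therefore $\Ha$ is the module category of a finite dimensional algebra.

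{\it Step 3: $P_i\cong I_i.$} This step adapts an argument of \cite{DK}, \cite{AIR}. By Serre duality, the equation $\chi(P_i,S_j)=0$ reads
$$
\hom(S_j,P_i)-\ext^1(S_j,P_i)=\delta_{ij}.
$$
So the minimal injective copresentation $0\to P_i\to I^0\xrightarrow{\partial}I^1$ has $I^0\cong I^1\oplus I_i.$ It follows that
$$
\hom(P_i,I^0)-\hom(P_i,I^1)=\hom(P_i,I_i)=\hom(P_i,P_i),
$$
and hence $\Hom(P_i,I^0)\to\Hom(P_i,I^1)$ is surjective.

Suppose $I^1$ has a simple subobject $S.$ Then $S$ also embeds in $\soc I^0=\soc P_i,$ and $S\hookrightarrow I^1$ extends to a map $P_i\to I^1.$ This map has the form $\partial g.$ But $g(S)\subset\soc I^0\subset\ker\partial,$ a contradiction. So $I^1=0$ and $P_i\cong I_i.$

In particular $A$ is self--injective. For $M\in\Ha$ we have $\Ext^2(P,M)=\Ext^1(M,P)^\vee=0,$ so $\Ext^i(P,M)=0$ for $i\ne0,3.$

{\it Step 4: perfectness.} Extend $\sF=-\otimes_A^{\mathbf L}P$ to all complexes, with values in dg modules over $\Da.$ For $M\in\Ha$ put $\bar M=\Hom(P,M).$ The truncation map $\bar M\to\RHom(P,M)$ gives $\sF\bar M\to M.$ Let $c(M)$ be its cone.

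We have $c(P_i)=0,$ so $c(M)\cong c(M_n)[n]$ for an $n$--th syzygy $M_n$ of $M.$ For fixed $E\in\Da,$ the complexes $\RHom(E,M)$ and $\RHom(E,\sF\bar M)=\bar M\otimes^{\mathbf L}_A\RHom(E,P)$ are bounded above uniformly in $M\in\Ha.$ Letting $n\to\infty$ gives $c(M)=0.$ Therefore
\begin{equation}\label{adj}
\RHom_A(\bar S_i,\RHom(P,E))\cong\RHom(S_i,E).
\end{equation}
The right side is finite dimensional, so $\RHom(P,E)$ has finite injective dimension. It is perfect because $A$ is self--injective. Thus $P$ is $EZ$--spherical over $A.$

By (\ref{adj}), the class of $\RHom(P,E)$ is $\sum\chi(S_i,E)[\bar I_i].$ This gives the second formula in (\ref{action}). Finally, $\RHom(P,S_i)$ has cohomology $\bar S_i$ in degrees $0$ and $3.$ Under $\sF,$ the first copy maps isomorphically to $S_i,$ so $T_P(S_i)\cong S_i[-2].$
\end{proof}

\begin{proof}[Proof of theorem \ref{thm2}]
The periods of classes in $\Lambda_\Na$ are holomorphic functions of $q,$ divisible by $q.$ Suppose that $\sigma_\tau$ restricts to $\Na_j,$ and that the periods of $\Na_j$ are divisible by $q^j.$ Dividing the central charge by $q^j,$ and lowering phases by $2j\Re\tau,$ gives a degeneration $\sigma^{(j)}$ on $\Na_j.$ Its monodromy is $\Phi[2j],$ and its massless subcategory is $\Na_{j+1}.$ By theorem \ref{thm1} i), both suppositions pass to $j+1.$ The nonzero periods have bounded orders of vanishing, so $\Na_j=0$ for large $j.$

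By lemma \ref{approx}, $\Na_1$ is approximating in $\Da,$ and $\Na_{j+1}$ is approximating in $\Na_j.$ The octahedral axiom shows that each $\Na_j$ is approximating in $\Da.$ Proposition \ref{algebra} now gives i).

By (\ref{action}), $T_j$ is trivial on $\Lambda_\Na$ and on $\Lambda/\Lambda_\Na.$ Also $T_j[2]$ fixes $\sigma_\tau|_{\Na_j}$ for one $\tau,$ and hence for all $\tau$ with $\Im\tau\gg0.$ Put $U_j=T_jT_{j+1}\cdots.$ There are morphisms $E\to U_jE$ with cones in $\Na_j.$ We show by descending induction that
\begin{equation}\label{ind}
U_j[2-2j]\,(\sigma_\tau|_{\Na_j})=\sigma_{\tau+1}|_{\Na_j}.
\end{equation}
The statement for $j+1$ says that $U_{j+1}$ satisfies the hypotheses of theorem \ref{thm1} ii) for $\sigma^{(j)}.$ Since $U_{j+1}^{-1}\Phi[2j]$ is trivial on the lattice of $\Na_j,$ it fixes $\sigma^{(j)}.$ So $U_{j+1}[-2j]$ takes $\sigma_\tau|_{\Na_j}$ to $\sigma_{\tau+1}|_{\Na_j}.$ Composing with $T_j[2]$ gives (\ref{ind}).

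For $j=1,$ this allows us to apply theorem \ref{thm1} ii) on $\Da$ with $T=U_1.$ The action of $\Psi=U_1^{-1}\Phi$ on $\Lambda$ is unipotent and of finite order, so it is trivial. This proves ii).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
The hypotheses of theorem \ref{thm2} hold, and $\Na\ne0$ since $k\ne0.$ We have $\Na_1=\dots=\Na_a$ and $\Na_{a+1}=0,$ so $\Phi\cong T_P^a\Psi.$ All objects of the heart have the same phase, so its simple objects are the massless stable objects. After a shift, their classes are positive multiples of $\delta.$ Formula (\ref{count}) follows from (\ref{action}). If $k=1,$ it forces $a=1$ and $A=\CC.$ Then $P=S$ is spherical.
\end{proof}

\section{Applications}

We describe what the theorems say about some familiar kinds of discriminant points.

\begin{example}
Consider the situation of conjecture 1 in \cite{AHK}. On a projective Calabi--Yau threefold, a single stable object $S$ becomes massless, its central charge has a simple zero, and the monodromy is unipotent on $\Lambda.$ By theorem \ref{thm2}, $\Phi$ agrees on $\Stab^\circ$ with $T_P,$ where $P$ is the universal iterated self--extension of $S.$ In particular, the noncommutative deformation algebra of $S$ is finite dimensional.

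If $\Ext^1(S,S)=0,$ as is taken to be the case in \cite{AHK}, then $P=S$ and we obtain the conjectured formula. Otherwise the formula has to be corrected. For $S=\Oa_C(-1)$ on a flopping curve $C,$ the algebra is the contraction algebra and $T_P$ is the twist of \cite{DW}.
\end{example}

\begin{example}
Formula (\ref{count}) turns the monodromy of the periods into a count of massless branes, as in \cite{St}. Let $a=1.$ If $k=2,$ there are two possibilities: two orthogonal spherical objects of class $\delta,$ or a single stable object with $A=\CC[t]/(t^2).$

The formula is also an obstruction. Periods with $K=\ZZ\delta$ and $k<0$ cannot be the central charges of a degeneration on any Calabi--Yau threefold. So the inverse of a spherical twist never occurs as the monodromy at such a point.
\end{example}

\begin{example}
Let $X$ be Calabi--Yau of dimension $n\ge2.$ Suppose that a single stable object $S$ becomes massless, that $S$ is spherical, and that $Z_\tau(S)$ is $q^{(n-1)/2}$ times a unit in $q.$ This is the behavior of the vanishing period at an ordinary double point. In one turn, the phase of $S$ increases by $n-1.$ Since $T_S(S)=S[1-n],$ theorem \ref{thm1} shows that $T_S^{-1}\Phi$ has finite order on $\Stab^\circ.$ It acts trivially if $\Phi$ and $T_S$ agree on $\Lambda.$

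The same argument applies to the twist \cite{HT} of a $\mathbb P^m$--object, if its central charge is $q^m$ times a unit.
\end{example}

\begin{example}
Consider one of the configurations of \cite{H} in a projective Calabi--Yau variety $X$: a subvariety fibered over a smooth base $B,$ together with an $EZ$--spherical object. It gives a functor $\sF:{\rm D}(B)\to{\rm D}(X)$ whose twist $T$ satisfies
$$
T\sF\cong\sF(-\otimes\omega_B)[1-e],\qquad e=\dim X-\dim B.
$$
The proposal of \cite{AHK} is that the massless branes are the objects coming from ${\rm D}(B).$

Suppose that a degeneration has this property in the following sense. There is a family of stability conditions on ${\rm D}(B),$ with monodromy $-\otimes\omega_B[1-e],$ whose stable objects are taken by $\sF$ onto the light stable objects, with the same phases and central charges. Then the hypotheses of theorem \ref{thm1} ii) hold. So $\Phi$ agrees on $\Stab^\circ$ with the $EZ$--twist up to finite order, and exactly if they agree on $\Lambda.$ Thus, in every dimension, this description of the massless branes implies the $EZ$--monodromy conjecture. No information about the massive branes is needed.
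\end{example}

\begin{example}
Near the orbifold point of the mirror quintic, the periods have the form $Z_\tau=q^{1/5}(Z_0+o(1)),$ and the monodromy on $\Lambda\cong\ZZ^4$ has order five. Its characteristic polynomial is irreducible, so the eigenvector $Z_0$ is injective on $\Lambda.$

Let $\sigma_\tau$ be any lift of these periods with monodromy $\Phi.$ Dividing the central charge of $\sigma_{5\tau}$ by $e^{2\pi i\tau}$ gives a degeneration with monodromy $\Phi^5[2]$ and no massless objects. By theorem \ref{thm1}, $\Phi^5[2]$ acts trivially on $\Stab^\circ.$ The expected monodromy is the inverse of $T_{\Oa_X}\circ(-\otimes\Oa_X(1)),$ for which this relation is known \cite{CK}, and Gepner stability conditions are constructed in \cite{ALT}. The argument shows that the relation is forced for every lift.
\end{example}

\end{document}
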